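\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\GG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\oX}{\overline X}
\newcommand{\head}[1]{\medskip\noindent{\textbf{\sffamily #1}}}

\title[Complete subvarieties of exceptional Shimura varieties]
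{Complete subvarieties of exceptional Shimura varieties in char $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the maximal dimension of a complete subvariety of a noncompact Shimura
variety of type $E_6$ or $E_7$, modulo all but finitely many primes: its codimension is $4$
and $6$ respectively. The proof uses no abelian varieties, and it gives a formula
for every arithmetic quotient of a Hermitian symmetric domain attached to a $\Q$-simple group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $G$ is an adjoint $\Q$-simple group which is isotropic over $\Q$ and whose
symmetric space $D$ is Hermitian, and $\Gamma\subset G(\Q)\cap G(\R)^0$ is a neat arithmetic
subgroup. Then $X=\Gamma\backslash D$ is a smooth quasi-projective variety which is not
complete. We put $n=\dim X$. Choose a model of $X$ over a finitely generated ring $R\subset\C$.
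A statement holds for \emph{almost all reductions} of $X$ if, for some nonzero $f\in R$, it holds for $X_k$
for every homomorphism from $R[1/f]$ to an algebraically closed field $k$ of char $p>0$. For a model
over a ring of algebraic integers this means all but finitely many primes.

The problem of finding the largest complete subvarieties of a moduli space goes back to Oort
\cite{Oort}. For $\mathcal A_g$ in char $p$ the smallest possible codimension is $g$: the
locus of $p$-rank zero is complete of codimension $g$ \cite{Oort}\cite{Koblitz}, and van der Geer
showed that this is optimal \cite{vdG}. For the moduli of quasi-polarized K3 surfaces the smallest
codimension is $2$ \cite{GK}. Over $\C$ the answer for $\mathcal A_g$ is quite different
\cite{KS}\cite{GMST}. The locus of $p$-rank zero is complete because a degenerating abelian variety
acquires a torus. Shimura varieties of exceptional type carry no universal abelian variety, and they are
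not known to be moduli spaces of motives, so this argument is not available for them.

\head{Exceptional Shimura varieties.}
Write $G=\mathrm{Res}_{K/\Q}G'$, where $K$ is totally real of degree $d$ and $G'$ is absolutely simple.

\begin{thm}\label{t-exc}
For almost all reductions of $X$, the maximal dimension of a complete subvariety of $X_k$ is

$(i)$ $16d-4=n-4$ if $G'$ is of type $E_6$, and

$(ii)$ $27d-6=n-6$ if $G'$ is of type $E_7$.
\end{thm}

The proof is given in Section \ref{s-main}. The only general construction we know of for these varieties is
to cut the Baily--Borel compactification by hyperplanes (cf.\ \cite[Section 1.1]{GMST}). It gives
dimension $11d-1$ and $17d-1$ respectively. For example, for the $27$-dimensional variety of type $E_7$
it gives $16$, whereas the maximum in char $p$ is $21$.

\head{The general formula.}
The Dynkin diagram of each simple factor of $G_\C$ has a special vertex, determined by $D$.
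Let $F_1$ be a proper rational boundary component of $D$ of maximal dimension. Its normalizer
is a parabolic subgroup, obtained by deleting a set $I(F_1)$ of vertices. Let
$c=c(G)$ be the least number of vertices on a path which starts at a special vertex and ends in $I(F_1)$.
The possible values are listed in \ref{ss-boundary}.

\begin{thm}\label{t-general}
For almost all reductions of $X$, the maximal dimension of a complete subvariety of $X_k$ is $n-c$.
\end{thm}

The theorem is proved in Section \ref{s-main}, using Sections \ref{s-vanishing} to \ref{s-residues}.
It gives $c=g$ for $\mathcal A_g$ and $c=2$ for K3 surfaces, as it should. It also covers
the groups of type $D$ which are not of abelian type. The answer does not depend on how $p$
decomposes in $K$. Our method does not say which primes have to be excluded.

\head{Powers of the canonical class.}
The upper bound in Theorem \ref{t-general} is cohomological. The next result shows that in char $p$ there is
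no other obstruction.

\begin{thm}\label{t-powers}
In $H^*(X(\C),\Q)$ we have $c_1(K_X)^{n-c+1}=0$ and $c_1(K_X)^{n-c}\neq 0$.
\end{thm}

The vanishing is proved in Section \ref{s-vanishing}, and the nonvanishing in Section \ref{s-main}.
For $\mathcal A_g$ and for K3 surfaces see \cite{vdG}\cite{GK}. Franke \cite{Franke} has described in general
which invariant forms survive in the cohomology of congruence quotients, by means of Eisenstein series.
We give a direct argument which averages over Hecke translates, as Venkataramana \cite{Venk} does for compact quotients.

\head{The construction.}
In place of an abelian scheme we use the flat bundle attached to the adjoint representation.
In Section \ref{s-frob} we show that modulo $p$ it is the inverse Cartier transform of its own
Higgs bundle. The idea of deducing such a structure from rigidity is due to Esnault and
Groechenig \cite{EG}. It has been applied to exceptional Shimura varieties in \cite{PST}\cite{BST}.
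We include a proof because we need compatibility with the Lie bracket and with residues.

The result is a zip in the sense of \cite{PWZ} on a toroidal compactification. For Hodge type
such a zip was constructed in \cite{GoKo}. In Section \ref{s-HW} we attach a Hasse--Witt operator to each simple root.
Along a path starting at a special vertex, asking these operators to be nilpotent costs at most one dimension
per vertex. In Section \ref{s-residues} we show that at a boundary point
the residue of the connection prevents one of the first $c$ of them from being nilpotent.

\section{Preliminaries}

\subsection{Roots}\label{ss-roots}
Write $G_\R=\prod_v G_v$ and $D=\prod_v D_v$, where $v$ runs through the real places of $K$. No $G_v$ is compact
because $G$ is isotropic. Let $\GG$ be the pinned split adjoint group over $\Z$ with $\GG_\C\simeq G_\C$. Let $T$ be its maximal
torus, $W$ the Weyl group, and $\g=\bigoplus_v\g_v$ the Lie algebra. All the $\g_v$ are
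copies of one Lie algebra $\s$, which is simple over $\C$. For a simple root $\alpha$ let $\omega_\alpha$ be the
fundamental weight. For $x\in X_*(T)_\R$ let $x^+$ be its dominant $W$-conjugate.

The domain $D$ determines a dominant cocharacter $\mu$, nontrivial on each factor, which gives a grading
$\g=\g^{-1}\oplus\g^0\oplus\g^1$. The \emph{special vertices} are the simple roots $\alpha$ with
$\langle\alpha,\mu\rangle=1$. Let $P,L,Q,U$ be the standard subgroups with Lie algebras
$\g^{\le0},\g^0,\g^{\ge0},\g^1$. The compact dual of $D$ is $\check D=(\GG/P)(\C)$, and $U$ is commutative of dimension $n$.
For $a$ in $P$ or $Q$ we write $\bar a$ for its image in $L$.

\subsection{Boundary components}\label{ss-boundary}
For the facts in this subsection see \cite[Chapter III]{AMRT}, \cite[Sections 1--3]{BB} and \cite{WK}.
The proper boundary components of $D_v$ fall into orbits indexed by $1\le r\le \mathrm{rank}\, D_v$.
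Those in the closure of a component of index $r$ have index at least $r$. The normalizer
of a component of index $r$ is the parabolic subgroup obtained by deleting a set $I_r$ of vertices.
This set is stable under the opposition involution.

The table uses Bourbaki's numbering, up to symmetries of the diagram.
It lists a path starting at the special vertex, the sets $I_r$, and the least number $\ell(r)$ of vertices on a path
from the special vertex to $I_r$.
$$
\begin{array}{l|l|l|l}
\text{type} & \text{path} & I_r & \ell(r)\\ \hline
A_{m-1},\ SU(b,m-b),\ 2b\le m & b,b-1,\dots,1 & \{r,m-r\} & b-r+1\\
C_m & m,m-1,\dots,1 & \{r\} & m-r+1\\
B_m,\ D_m^{\R} & 1,2 & \{2\},\ \{1\} & 2,\ 1\\
D_m^{\mathbb H},\ 2r\le m-2 & m,m-2,m-3,\dots,2 & \{2r\} & m-2r\\
D_m^{\mathbb H},\ 2r\ge m-1 & m,m-2,m-3,\dots,2 & \text{contains } m & 1\\
E_6 & 1,3,4,2 & \{2\},\ \{1,6\} & 4,\ 1\\
E_7 & 7,6,5,4,3,1 & \{1\},\ \{6\},\ \{7\} & 6,\ 2,\ 1
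\end{array}
$$
In each case $\ell(r)$ decreases with $r$, and the $\ell(r)$-th vertex of the path lies in $I_r$.

A proper rational boundary component of $D$ is a product $F=\prod F_v$ of proper boundary components,
of indices $r_v(F)$ say. Its normalizer $P_F$ is a maximal $\Q$-parabolic subgroup. Let $I(F)$ be the
union of the sets $I_{r_v(F)}$. The standard rational boundary components form a chain,
so every $F$ is conjugate to a component in the closure of $F_1$. Hence $r_v(F)\ge r_v(F_1)$ for all $v$.
By definition $c=\min_v\ell(r_v(F_1))$.

\begin{lem}\label{l-path}
There is a path $\alpha_1,\dots,\alpha_c$ in the Dynkin diagram such that $\alpha_1$ is special
and such that the path meets $I(F)$ for every proper rational boundary component $F$.
\end{lem}
\begin{proof}
Choose $v$ with $\ell(r_v(F_1))=c$, and take the first $c$ vertices of the path in the table.
For any $F$ we have $\ell(r_v(F))\le c$.
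\end{proof}

We will also need the Hermitian part of a rational Levi subgroup of $P_F$. It is a semisimple
$\Q$-subgroup $G_h$, possibly with compact real factors, and it commutes with a one-dimensional $\Q$-split torus $A\subset P_F$.
For a suitable $x\in D$ the orbit $Y=G_h(\R)^0x$ is a totally geodesic Hermitian subdomain of $D$, and a partial Cayley transform
carries $Y$ to $F$. The Zariski closure of $F$ in $\check D$ is the closed orbit of $P_F(\C)$.
So the compact dual $\check Y\subset\check D$ is a $G(\C)$-translate of this closed orbit.

\subsection{The adjoint bundle}\label{ss-bundle}
Fix a smooth projective toroidal compactification $\oX$ whose boundary $B=\sum B_i$ has simple
normal crossings, and a very ample $\cO(1)$ on it. Put $\Theta=T_{\oX}(-\log B)$.
The adjoint representation of $\Gamma$ underlies a polarized variation of Hodge structure with unipotent local monodromy.
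Let $(\cH,\nabla)=\bigoplus_v(\cH_v,\nabla)$ be its Deligne extension to $\oX$ \cite{Deligne}.
We use the following standard facts.

\smallskip
(1) The divisor $K_{\oX}+B$ is the pullback of an ample divisor on the Baily--Borel compactification
\cite[Proposition 3.4]{Mumford}. So $K_X$ is ample on $X$, and $(K_{\oX}+B)^n>0$.

(2) There is a $P$-torsor $J_P$ on $\oX$ such that $\cH=J_P\times^P\g$ as a filtered bundle of Lie algebras.
In a local section of $J_P$ we have $\nabla=d+\ad\eta$ for a $\g$-valued logarithmic $1$-form $\eta$.
The Kodaira--Spencer map
$$
\Theta\to J_P\times^P(\g/\g^{\le 0}),\qquad \xi\mapsto\eta(\xi) \bmod \g^{\le0}
$$
is an isomorphism \cite[Section 3]{Mumford}\cite[Section 4]{Harris}.

(3) Let $J_L$ be the $L$-torsor induced by $J_P$, and put $\cE=J_L\times^L\g=\bigoplus_{v,i}\cE_v^i$.
We identify $\Theta$ with $\cE^1$ by (2). Then $\cE$ is the Higgs bundle of the variation, with Higgs field $\xi\mapsto\ad\xi$.
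Every subsheaf of $\cE_v$ which is stable under $\ad\Theta$ has degree $\le0$. This follows from \cite{Simpson} by restriction to a general
complete intersection curve. The rational Chern classes of $\cH_v$, hence those of $\cE_v$, vanish because the residues are
nilpotent \cite[Appendix B]{EV}.

(4) The logarithm $N_i$ of the monodromy around $B_i$ lies in the open cone attached to
a proper rational boundary component $F$, and $P_F$ is the Jacobson--Morozov parabolic of $N_i$
\cite[Chapter III]{AMRT}. Thus if $h\in X_*(T)$ is the neutral element of an $\mathfrak{sl}_2$-triple
through a conjugate of $N_i$, then $I(F)$ is the set of simple roots $\alpha$ with $\langle\alpha,h^+\rangle>0$.
At every point of $B_i$, the residue of $\eta$ along $B_i$ lies in the adjoint orbit $O_i$ of $N_i$.

\subsection{Rigidity}\label{ss-rigid}
By a \emph{flat $\s$-bundle} we mean a bundle of Lie algebras on $\oX$, or on a reduction of $\oX$,
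with fibres isomorphic to $\s$, together with an integrable logarithmic connection which respects the bracket and has nilpotent residues.

If $G$ has real rank at least $2$, then by Margulis \cite[Chapters VIII and IX]{Margulis} every finite-dimensional complex representation $V$ of $\Gamma$
has $H^1(\Gamma,V)=0$. Moreover, $V$ agrees on a subgroup of finite index with an algebraic representation of the simply connected cover of $G_\C$.

\begin{lem}\label{l-rigid}
Assume $G$ has real rank at least $2$. Then there are only finitely many flat $\s$-bundles over $\C$ up to isomorphism.
Each of them has finite monodromy or is isomorphic to some $\cH_v$.
\end{lem}
\begin{proof}
By \cite{Deligne}, a flat $\s$-bundle is determined by its monodromy $\rho\colon\Gamma\to\Aut(\s_\C)$.
Since $H^1(\Gamma,\s_\C)=0$, the conjugacy class of $\rho$ is open in the variety of all such homomorphisms.
So there are finitely many classes.

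Suppose $\rho$ has infinite image. On a normal subgroup $\Gamma_0$ of finite index it is algebraic, with nonzero differential
$\bigoplus\g_{v,\C}\to\s_\C$. The differential is an isomorphism on one factor $\g_{v,\C}$. It vanishes on the other factors, since their
images are central. So we may assume $\rho=\Ad_v$ on $\Gamma_0$. For $\gamma\in\Gamma$, the automorphism
$\Ad_v(\gamma)^{-1}\rho(\gamma)$ commutes with $\Ad_v(\Gamma_0)$. By Borel density it commutes with all inner automorphisms, so it is the identity.
\end{proof}

\subsection{Spreading out}\label{ss-spread}
By Chevalley's theorem we may replace $R$ with any larger finitely generated subring of $\C$.
So we can assume the following.

\smallskip
(1) $R$ is smooth over $\Z$, and $6$ is invertible in $R$. Over $R$, the exponential identifies $\g^1$ with $U$,
and $\Aut(\g)$ is the semidirect product of $\GG$ and the group of pinned automorphisms.

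(2) $(\oX,B)$ extends to a smooth projective $R$-scheme with connected geometric fibres and a relative simple normal crossing divisor.
The objects of \ref{ss-bundle} extend, the Kodaira--Spencer map remains an isomorphism,
$K_X$ is ample on the fibres of $X$, and $\Theta(a)$ is globally generated for some $a>0$.

(3) The degree inequality in \ref{ss-bundle} (3) holds on all geometric fibres. This uses openness of semistability.

(4) Each $O_i$ extends to a locally closed $\GG$-stable subscheme of $\g_R$ which contains the residues along $B_i$.
For a set $S$ of roots let $\g_S$ be the sum of the corresponding root spaces. If $O_i\cap\g_S$ is empty over $\C$, then it is empty over $R$.

(5) If the real rank is at least $2$, the bundles of Lemma \ref{l-rigid} extend over $R$. Those with finite
monodromy become trivial on a finite \'etale cover of $X_R$, so their reductions have zero $p$-curvature.

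\smallskip
Fix a prime $l$ which is invertible in $R$. By (2), the $l$-adic cohomology groups of the geometric fibres of $X_R$ form lisse sheaves on
$\operatorname{Spec}R$, and the same holds for $\oX_R$. So a polynomial in Chern classes vanishes on one geometric fibre if and only if it vanishes on all of them.

\subsection{Zip orbits}\label{ss-zip}
Let $k$ be algebraically closed of char $p>0$. We write $\Fr$ for the absolute Frobenius of a $k$-scheme, and also for
the Frobenius of a group or vector space given over $\F_p$. Let $\delta$ be a pinned automorphism of $\GG_k$, and put $\varphi=\delta\circ\Fr$.
The group
$$
\sE=\{(a,b)\in P_k\times Q_k \mid \bar b=\Fr(\bar a)\}
$$
acts on $\GG_k$ on the right by $g\mapsto a^{-1}g\,\delta(b)$. This is the action attached to the algebraic zip datum
$(\GG_k,P,\delta(Q),\varphi)$. The differential of $\varphi$ is zero, so the following applies.

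\begin{thm}[{\cite[Sections 5--8]{PWZ}}]\label{t-PWZ}
There are finitely many $\sE$-orbits, and each meets the normalizer $N(T)$ of $T$.
The reduced stabilizers are extensions of finite groups by unipotent groups.
Every orbit has codimension at most $n$. Exactly one has codimension $n$, and it lies in the closure of every orbit.
\end{thm}

\section{Vanishing of powers of the canonical class}\label{s-vanishing}

In this section we work over $\C$. Let $G_h,A,x,Y$ be attached to $F_1$ as in \ref{ss-boundary}.

\begin{lem}\label{l-schubert}
The restriction map $H^{2j}(\check D,\R)\to H^{2j}(\check Y,\R)$ is injective for $j\le c-1$.
\end{lem}
\begin{proof}
After translating, we can assume $\check Y$ is the union of the Schubert cells indexed by those minimal coset representatives $w\in W$
whose support is disjoint from $I(F_1)$. It is enough to show that it contains every cell of dimension $j\le c-1$.

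Let $w=(w_v)$ be a minimal representative of length $j$. If $w_v\neq1$, then every reduced word for $w_v$ ends with
the reflection in the special vertex. So the support of $w_v$ is connected and contains the special vertex. It has at most
$c-1$ vertices, hence it cannot meet $I(F_1)$.
\end{proof}

We will use the equidistribution of Hecke points in the following form \cite{EO}. Put $G^+=G(\R)^0$, and let
$b_m\in G(\Q)\cap G^+$ be a sequence such that the cardinality of $\Gamma\backslash\Gamma b_m\Gamma$ tends to infinity.
Then for any bounded continuous $f$ on $\Gamma\backslash G^+$ and any $g\in G^+$, the average of $f(ag)$ over
$a\in\Gamma\backslash\Gamma b_m\Gamma$ tends to the integral of $f$ for the invariant probability measure.
One can take the $b_m$ to be the powers of a nontrivial element of $A(\Q)\cap A(\R)^0$.

\begin{prop}\label{p-vanishing}
We have $c_1(K_X)^{n-c+1}=0$ in $H^*(X(\C),\Q)$.
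\end{prop}
\begin{proof}
\emph{Step 1.} Let $\omega$ be a closed form on $X$ of degree $2c-2$ with compact support. By Poincar\'e duality it is enough
to show that $\omega$ pairs to zero with $c_1(K_X)^{n-c+1}$. Regard $\omega$ as a form on $D$ and put
$$
\bar\omega=\int_{\Gamma\backslash G^+}g^*\omega\,dg .
$$
This is an invariant form, and $\int_X\omega\wedge\gamma=\int_X\bar\omega\wedge\gamma$ for every invariant form $\gamma$ of complementary degree.
Since $c_1(K_X)$ is represented by an invariant form, it is enough to show $\bar\omega=0$.

Invariant forms on $D$ and on $Y$ are identified with the cohomology of $\check D$ and of $\check Y$, compatibly with restriction.
So by Lemma \ref{l-schubert}, it is enough to show $\bar\omega|_Y=0$. Let $\beta$ be the Hodge dual of $\bar\omega|_Y$ on $Y$.
It is invariant, hence closed.

\smallskip
\emph{Step 2.} Let $a\in G(\Q)\cap G^+$. Let $\Gamma'$ be a subgroup of finite index in $\Gamma\cap G_h(\R)^0$ with
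$a\Gamma'a^{-1}\subset\Gamma$. Consider
$$
(\Gamma'\backslash Y)\times A(\R)^0\to X,\qquad (y,t)\mapsto aty .
$$
This map is proper, because $G_hA$ is a reductive $\Q$-subgroup of $G$ and $\Gamma'$ is an arithmetic subgroup of it.
So the product of $\beta$ with the pullback of $\omega$ is a closed form with compact support on the source.
By Stokes' theorem its integral over the slice at $t$ is independent of $t$, and it is zero for large $t$. Therefore
$$
\int_{\Gamma'\backslash Y}a^*\omega\wedge\beta=0 .
$$

\emph{Step 3.} Define $f$ on $\Gamma\backslash G^+$ by $((g^*\omega)|_Y\wedge\beta)_x=f(g)\,\mathrm{vol}_{Y,x}$.
It is continuous with compact support. By Step 2, the function $h\mapsto f(ah)$ has integral zero
on $\Gamma'\backslash G_h(\R)^0$. Hence each Hecke average of $f$ has integral zero on
$(\Gamma\cap G_h(\R)^0)\backslash G_h(\R)^0$.

This space has finite volume, and the averages are uniformly bounded. By equidistribution and dominated convergence,
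$\int_{\Gamma\backslash G^+}f=0$. This says that $\bar\omega|_Y\wedge\beta=0$, so $\bar\omega|_Y=0$.
\end{proof}

\section{The adjoint bundle modulo $p$}\label{s-frob}

In this section we assume that $G$ has real rank at least $2$. We work on a reduction $\oX_k$, and use the same letters for the reductions of the
objects in \ref{ss-bundle}.

\subsection{The inverse Cartier transform}\label{ss-cartier}
We recall the transform of Ogus and Vologodsky \cite{OV}, in the explicit form given in \cite{LSZ}, for the Higgs bundle $\cE$.

Since $R$ is smooth over $\Z$, the pair $(\oX_k,B)$ lifts to $W_2(k)$. Cover the lift by affine charts with \'etale coordinates $z_1,\dots,z_n$
in which $B$ is a union of coordinate hyperplanes. On the $a$-th chart let $F_a$ be the lift of Frobenius with $F_a^*z_j=z_j^p$.
Then $\zeta_a=dF_a/p$ is a logarithmic $1$-form with values in $\Fr^*\Theta$. Explicitly, it is the sum over $j$ of
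$$
\frac{dz_j}{z_j}\otimes\Fr^*(z_j\partial_j)\qquad\text{or}\qquad z_j^{p-1}dz_j\otimes\Fr^*\partial_j ,
$$
according as $z_j$ does or does not define a component of $B$. The differences of the lifts give a $1$-cocycle $h_{ab}$ with values in
$\Fr^*\Theta$ such that $\zeta_b-\zeta_a=\nabla^{\rm can}h_{ab}$, where $\nabla^{\rm can}$ is the canonical connection on a Frobenius pullback
\cite[Sections 2 and 4.2]{DI}.

We have $\Fr^*\Theta=\Fr^*J_L\times^L\g^1$. So the elements $\exp(h_{ab})$ glue the restrictions of $\Fr^*J_L\times^LQ$ to the charts
into a $Q$-torsor $J'_Q$, which induces the $L$-torsor $\Fr^*J_L$. Put
$$
\cH'=J'_Q\times^Q\g=\textstyle\bigoplus_v\cH'_v .
$$
Since $\g^1$ is abelian, the connections $\nabla^{\rm can}+\ad\zeta_a$ are integrable and glue to a connection $\nabla'$.
Each $\cH'_v$ is a flat $\s$-bundle, and the construction has the following properties.

\smallskip
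(1) $\cH'_v$ has a horizontal filtration with graded pieces $(\Fr^*\cE_v^i,\nabla^{\rm can})$. Its smallest step is $\Fr^*\cE^1_v$.

(2) The residue of $\nabla'$ along a component $z_j=0$ of $B$ is $\ad\Fr^*(z_j\partial_j)$.

(3) On $X_k$, the $p$-curvature of $\nabla'$ sends $\xi\in\Fr^*\Theta\subset\cH'$ to $-\ad\xi$.

\smallskip
For (3), note that on $X_k$ we have $\nabla'_{\partial_j}=\partial_j+z_j^{p-1}u$ with $u=\ad\Fr^*\partial_j$.
Here $u$ is horizontal and $u^3=0$. So the $p$-th power of this operator is $\partial_j^{p-1}(z_j^{p-1})u=-u$.

\begin{lem}\label{l-bounded}
The vector bundles $\cH'_v$, for all the reductions of $\oX_R$, form a bounded family over $R$.
\end{lem}
\begin{proof}
By \ref{ss-cartier} (1) and \ref{ss-bundle} (3), the Chern classes of $\cH'_v$ are numerically trivial. So its degree is zero and its
Hilbert polynomial is fixed. By Langer \cite[Theorem 4.2]{Langer}, the torsion free sheaves on the geometric fibres of $\oX_R$
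with fixed Hilbert polynomial and with maximal slope bounded from above form a bounded family. So we need to bound the maximal slope.

First let $\cF\subset\cH'_v$ be a subsheaf stable under $\nabla'$. Then $\gr^i\cF\subset\Fr^*\cE^i_v$ is stable under $\nabla^{\rm can}$.
By Cartier descent at the generic point, there is a saturated subsheaf $\mathcal A^i\subset\cE_v^i$ of the same rank with
$\gr^i\cF\subset\Fr^*\mathcal A^i$. Since $\cF$ is stable under the $p$-curvature, \ref{ss-cartier} (3) shows that
$\mathcal A=\bigoplus\mathcal A^i$ is stable under $\ad\Theta$. Therefore
$$
\deg\cF\le p\deg\mathcal A\le0 .
$$

Now let $0=\cF_0\subset\dots\subset\cF_m=\cH'_v$ be the Harder--Narasimhan filtration, with slopes $\sigma_1>\dots>\sigma_m$.
For $0<i<m$ we have $\deg\cF_i>0$, so $\cF_i$ is not stable under $\nabla'$. Hence the linear map
$\cF_i\to(\cH_v'/\cF_i)\otimes\Theta^\vee$ induced by $\nabla'$ is nonzero. By \ref{ss-spread} (2), $\Theta^\vee$ is a subbundle
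of a sum of copies of $\cO(a)$. Thus $\sigma_i\le\sigma_{i+1}+\deg\cO(a)$. As $\sigma_m\le0$, we get
$\sigma_1\le\dim\s\cdot\deg\cO(a)$, which is independent of $p$.
\end{proof}

\begin{prop}\label{p-periodic}
For almost all reductions there is an isomorphism $\iota\colon(\cH',\nabla')\to(\cH,\nabla)$ which respects the Lie brackets.
\end{prop}
\begin{proof}
Take a family of vector bundles, over an $R$-scheme of finite type, which contains all the $\cH'_v$. After stratifying the base, brackets and
logarithmic connections on its members are parametrized by a scheme of finite type. So we obtain an $R$-scheme $M$ of finite type and
a family of flat $\s$-bundles over $M$ in which all the $(\cH'_v,\nabla')$ occur.

Consider the set of points of $M$ at which the bundle is geometrically isomorphic to one of the finitely many bundles of \ref{ss-spread} (5).
It is constructible, and by Lemma \ref{l-rigid} it contains the generic fibre of $M\to\operatorname{Spec}R$.
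After localizing $R$ it is all of $M$.

By \ref{ss-cartier} (3), the $p$-curvature of $\cH'_v$ has kernel $\bigoplus_{u\neq v}\Fr^*\cE_u^1$ in $\Fr^*\Theta$.
In particular it is nonzero, so $\cH'_v\simeq\cH_{\pi(v)}$ for some place $\pi(v)$. The kernels are different for different $v$,
so $\pi$ is a permutation. Take $\iota$ to be the sum of these isomorphisms.
\end{proof}

\subsection{The zip map}\label{ss-zipmap}
Fix $\iota$. We regard a point $s$ of $J_P$ as an isomorphism from $\g$ to a fibre of $\cH$, and a point $t$ of $J'_Q$ as an isomorphism from $\g$ to a fibre of $\cH'$.
Let $\bar s\in J_L$ and $\bar t\in\Fr^*J_L$ be their images. Then
$$
\cT=\{(s,t)\in J_P\times_{\oX_k}J'_Q \mid \bar t=\Fr^*\bar s\}
$$
is an $\sE$-torsor over $\oX_k$. For $(s,t)\in\cT$ the composite $s^{-1}\iota t$ is an automorphism of $\g$. By \ref{ss-spread} (1) we can write
$$
s^{-1}\iota t=g(s,t)\,\delta
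$$
where $g(s,t)\in\GG_k$ and $\delta$ is a pinned automorphism. Since $\oX_k$, $P$ and $Q$ are connected, $\delta$ is constant.
Moreover $g(sa,tb)=a^{-1}g(s,t)\delta(b)$. So $g\colon\cT\to\GG_k$ is equivariant for the action in \ref{ss-zip}.

For an $\sE$-stable closed subset $Z\subset\GG_k$, the set $g^{-1}(Z)$ is the preimage of a closed subset of $\oX_k$, which we denote by $\oX_k(Z)$.
The next lemma uses the fact that automorphic line bundles are torsion on zip strata, as in \cite{GoKo}\cite{WZ}.

\begin{lem}\label{l-nonempty}
Let $Z\subset\GG_k$ be a nonempty $\sE$-stable closed subset whose components have codimension at most $j$.
Then $\oX_k(Z)$ is nonempty, and its components have codimension at most $j$.
\end{lem}
\begin{proof}
The claim about codimension holds because $\cT$ and $\GG_k$ are smooth.

Let $C_i\subset\GG_k$ be the union of the orbits of codimension at least $i$, and put $Y_i=\oX_k(C_i)$ with its reduced structure.
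By Theorem \ref{t-PWZ} we have $C_n\subset Z$, so it is enough to show $Y_n\neq\emptyset$.

The line bundle $\lambda=\cO(K_{\oX_k}+B)=(\det\cE^1)^{-1}$ is associated with $\cT$ by a character of $\sE$.
By Theorem \ref{t-PWZ}, this character has finite image on each stabilizer. So a fixed positive power of it is the weight of a nowhere vanishing
semi-invariant function on each orbit. The orbits in $C_i\setminus C_{i+1}$ are open and closed in this set.
Pulling back the functions, we see that $\lambda$ is torsion on $Y_i\setminus Y_{i+1}$.

By the localization sequence for Chow groups and induction on $i$, the class $c_1(\lambda)^i\cap[\oX_k]$ is represented by a $\Q$-cycle on $Y_i$.
Since $\lambda^n>0$, the set $Y_n$ is not empty.
\end{proof}

\section{Hasse--Witt operators}\label{s-HW}

This section concerns only the action in \ref{ss-zip}, for an arbitrary $\delta$. Let $o$ be the order of $\delta$, and put $q=p^o$.
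The \emph{stable rank} of a $q$-linear endomorphism of a finite-dimensional $k$-vector space is the rank of its high iterates.
We start with a well-known form of purity.

\begin{lem}\label{l-purity}
Let $S$ be an irreducible affine variety over $k$. Let $\Phi$ be a $q$-linear endomorphism of a free $\cO_S$-module of finite rank, with stable rank
at most $1$ at every closed point. Then each component of the closed set on which $\Phi$ is nilpotent has codimension at most $1$.
\end{lem}
\begin{proof}
The equation $\Phi(y)=y$ defines an affine scheme \'etale over $S$. It has $q$ points over a point of stable rank $1$, and one point over a point of stable rank $0$.
The zero section is open and closed in it, so its complement $S'$ is affine. The quotient $S'/\F_q^\times$ is the open subset of $S$ on which $\Phi$ is not
nilpotent. This subset is therefore affine. If it is nonempty, its complement is empty or has pure codimension $1$.
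\end{proof}

\subsection{The operators}
Let $\alpha$ be a simple root. Choose a positive multiple $\chi$ of $\omega_\alpha$ in the root lattice. Let $V$ be the irreducible representation of $\GG_k$
with highest weight $\chi$, which is defined over $\F_p$. For a cocharacter $\kappa$ of $T$ let $e(\kappa)$ be the $T$-equivariant projector
of $V$ onto the sum of the weight spaces on which $\kappa$ is largest. Put $e_i=e(\delta^i\mu)$, so that $e_o=e_0$. For $g\in\GG_k$ define the $q$-linear endomorphism
$$
\Phi_\alpha(g)=e_0\,g\,e_1\,\varphi(g)\,e_2\cdots e_{o-1}\,\varphi^{o-1}(g)\,e_o\,\Fr^o
$$
of $V$.

Let $(a,b)\in\sE$. The unipotent radical of $\delta^i(P)$ lowers the weights of $\delta^i\mu$, that of $\delta^i(Q)$ raises them,
and $\delta^i(L)$ commutes with $e_i$. Hence
$$
e_i\,\varphi^i(a)^{-1}=\varphi^i(\bar a)^{-1}e_i\qquad\text{and}\qquad
\varphi^i(\delta(b))\,e_{i+1}=\varphi^{i+1}(\bar a)\,e_{i+1}.
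$$
As $\varphi^o=\Fr^o$, it follows that
$$
\Phi_\alpha(a^{-1}g\,\delta(b))=\bar a^{-1}\,\Phi_\alpha(g)\,\bar a .
$$
So the stable rank of $\Phi_\alpha$ is constant on $\sE$-orbits. In particular, the closed set
$$
Z_\alpha=\{g\in\GG_k \mid \Phi_\alpha(g)\text{ is nilpotent}\}
$$
is $\sE$-stable.

\subsection{Monomial elements}\label{ss-monomial}
Let $g\in N(T)$, with image $w\in W$. Then $\tau=w\delta$ is an automorphism of finite order of the root system.
Let $\nu$ be the average of the $\tau^i\mu$, and let $\bar\mu$ be the average of the $\delta^i\mu$. Note that $(\tau^i\mu)^+=\delta^i\mu$. Write
$$
\bar\mu-\nu^+=\sum_\alpha m_\alpha(g)\,\alpha^\vee ,
$$
where the sum is over the simple roots. For $u\in W$ we have $\langle u\omega_\alpha,\tau^i\mu\rangle\le\langle\omega_\alpha,\delta^i\mu\rangle$.
Averaging over $i$ and then maximizing over $u$ gives $m_\alpha(g)\ge0$.
The point $\nu^+$ plays the role of a Newton point, and $m_\alpha(g)=0$ is the usual Hodge--Newton condition (cf.\ \cite{Kottwitz}).

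\begin{lem}\label{l-rank}
Let $g\in N(T)$.

$(i)$ We have $g\in Z_\alpha$ if and only if $m_\alpha(g)>0$.

$(ii)$ Assume that $\alpha$ is special, or that $\alpha$ is adjacent to a simple root $\beta$ with $m_\beta(g)>0$. Then $\Phi_\alpha(g)$ has stable rank at most $1$.
\end{lem}
\begin{proof}
The element $g_i=g\varphi(g)\cdots\varphi^{i-1}(g)$ of $N(T)$ has image $\tau^i\delta^{-i}$ in $W$, so $g_ie_ig_i^{-1}=e(\tau^i\mu)$.
Moving all the projectors to the left gives
$$
\Phi_\alpha(g)^j=e(\mu)\,e(\tau\mu)\cdots e(\tau^{jo}\mu)\,(g_o\Fr^o)^j .
$$
The last factor is bijective. So the stable rank is the sum of the dimensions of the weight spaces $V_\psi$ such that
$\langle\psi,\tau^i\mu\rangle=\langle\chi,\delta^i\mu\rangle$ for all $i$. The left side is never larger than the right side, so this condition
is equivalent to $\langle\psi,\nu\rangle=\langle\chi,\bar\mu\rangle$. Conjugating by $W$, we find that the stable rank is
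$$
\sum_{\langle\psi,\nu^+\rangle=\langle\chi,\bar\mu\rangle}\dim V_\psi .
$$
For every weight $\psi$ we have $\langle\psi,\nu^+\rangle\le\langle\chi,\nu^+\rangle\le\langle\chi,\bar\mu\rangle$.
The second inequality is strict exactly when $m_\alpha(g)>0$. This proves $(i)$.

For $(ii)$ we can assume $m_\alpha(g)=0$. Then
$$
\langle\alpha,\nu^+\rangle=\langle\alpha,\bar\mu\rangle+\sum_{\beta\neq\alpha}m_\beta(g)\,|\langle\alpha,\beta^\vee\rangle| ,
$$
which is positive under either assumption. Let $\psi\neq\chi$ be a weight. Then $\alpha$ occurs in $\chi-\psi$. Indeed, otherwise $\chi-\psi$ would be orthogonal to $\chi$,
and $\psi$ would be longer than $\chi$. Hence $\langle\psi,\nu^+\rangle<\langle\chi,\nu^+\rangle$. So only the highest weight line contributes to the stable rank.
\end{proof}

\begin{prop}\label{p-codim}
Let $\alpha_1,\dots,\alpha_j$ be a path in the Dynkin diagram with $\alpha_1$ special. Then $Z_{\alpha_1}\cap\dots\cap Z_{\alpha_j}$ is nonempty,
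and its components have codimension at most $j$ in $\GG_k$.
\end{prop}
\begin{proof}
Put $Z'=Z_{\alpha_1}\cap\dots\cap Z_{\alpha_{j-1}}$, which is $\GG_k$ if $j=1$. Every orbit in $Z'$ meets $N(T)$.
So by Lemma \ref{l-rank}, the stable rank of $\Phi_{\alpha_j}$ is at most $1$ on $Z'$.
The bound on the codimension follows by induction, applying Lemma \ref{l-purity} to the components of $Z'$.

For nonemptiness we use a twisted Coxeter element. Choose one simple root from each $\delta$-orbit, let $w$ be the product of the corresponding reflections,
and lift $w$ to $g\in N(T)$. Suppose $y\in X_*(T)_\R$ is fixed by $\tau=w\delta$. Then $\delta y-y=w^{-1}y-y$ is a combination of the chosen coroots.
Its coefficients sum to zero along each $\delta$-orbit, so it vanishes. Thus $y$ is fixed by $w$, hence it is orthogonal to the chosen roots.
As it is also fixed by $\delta$, we get $y=0$.

In particular $\nu=0$. Since $\bar\mu$ is dominant and nonzero on each simple factor, all the $m_\alpha(g)$ are positive. So $g$ lies in every $Z_\alpha$.
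\end{proof}

\section{Residues along the boundary}\label{s-residues}

We return to the setting of \ref{ss-zipmap}. The next result takes the place of the fact that a degenerating abelian variety has positive $p$-rank.

\begin{prop}\label{p-boundary}
Let $B_i$ be a component of $B$, and let $F$ be the rational boundary component attached to it in \ref{ss-bundle} $(4)$.
Then $\oX_k(Z_\alpha)$ is disjoint from $B_i$ for every $\alpha\in I(F)$.
\end{prop}
\begin{proof}
Let $x\in B_i(k)$. By Theorem \ref{t-PWZ} we can choose $(s,t)\in\cT$ over $x$ such that $g=g(s,t)$ lies in $N(T)$.
We use the notation of \ref{ss-monomial}. By Lemma \ref{l-rank} we must show that $m_\alpha(g)=0$ for $\alpha\in I(F)$.

\smallskip
\emph{Step 1.} We compute the residue at $x$ in two ways. Let $z$ be a coordinate defining $B_i$ near $x$. Let $y\in\g^1(k)$ represent the vector
$z\partial_z\in\Theta_x=\cE_x^1$ in the frame $\bar s$. Let $N\in\g(k)$ represent the residue of $\nabla$ along $B_i$ in the frame $s$.
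Then $N\in O_i(k)$. By \ref{ss-bundle} (2), $y$ is the component of $N$ in $\g^1$.

On the other hand, by \ref{ss-cartier} (2), the residue of $\nabla'$ is represented by $\Fr(y)$ in the frame $t$.
Since $\iota$ is horizontal and $s^{-1}\iota t=g\delta$, we get
$$
N=\Ad(g)\,\delta\Fr(y).
$$
Let $S$ be the set of roots occurring in $y$. By the last equation $N$ is a sum of root vectors, and the set of roots occurring in it is $\tau S$.
Since $y$ is a component of $N$, we have $S\subset\tau S$, hence $S=\tau S$. Therefore $N\in\g_S(k)$, and
$$
\langle\beta,\tau^j\mu\rangle=1\qquad\text{for all }\beta\in S\text{ and all }j .
$$

\emph{Step 2.} By \ref{ss-spread} (4), there is $N_0\in O_i(\C)\cap\g_S(\C)$. From now on we work in $\g_\C$.
The element $N_0$ has degree $1$ for each of the commuting gradings $\tau^j\mu$. By the graded Jacobson--Morozov theorem, it belongs to an
$\mathfrak{sl}_2$-triple whose neutral element $h$ has degree $0$ for all of them, where $[h,N_0]=2N_0$.
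Conjugating the triple by the common centralizer of the $\tau^j\mu$, we can assume $h\in X_*(T)$.
This does not change the degrees of $N_0$.

Let $\beta$ be a root with $\langle\beta,\tau^j\mu\rangle>0$. The grading $\tau^j\mu$ has no part of degree $2$, so the root space of $\beta$ commutes with $N_0$.
The eigenvalues of $\ad h$ on the centralizer of $N_0$ are nonnegative, so $\langle\beta,h\rangle\ge0$.
Thus no root takes opposite signs on $h$ and $\tau^j\mu$. This means that they lie in a common closed Weyl chamber.

\smallskip
\emph{Step 3.} Let $(\,,\,)$ be the Killing form on $X_*(T)_\R$. By Step 2, we have $(h,\tau^j\mu)=(h^+,\delta^j\mu)$ for every $j$. Averaging gives
$$
(h^+,\bar\mu)=(h,\nu)\le(h^+,\nu^+),
$$
that is,
$$
\sum_\alpha m_\alpha(g)\,(h^+,\alpha^\vee)\le0 .
$$
All the terms are nonnegative. So $m_\alpha(g)=0$ whenever $\langle\alpha,h^+\rangle>0$. By \ref{ss-bundle} (4), these are exactly the roots in $I(F)$.
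\end{proof}

\section{Proof of main results}\label{s-main}

\begin{proof}[Proof of Theorem \ref{t-general}]
By Proposition \ref{p-vanishing} and \ref{ss-spread}, the class $c_1(K_{X_k})^{n-c+1}$ vanishes in the $l$-adic cohomology of $X_k$.
Since $K_{X_k}$ is ample, its top self-intersection on any complete subvariety is positive.
So a complete subvariety has dimension at most $n-c$.

It remains to construct one of this dimension. If $G$ has real rank $1$, then $c=1$ and the boundary of the Baily--Borel compactification is finite.
This remains true for almost all reductions. A component of a hyperplane section which misses the boundary is then complete of dimension $n-1$.

Now assume the real rank is at least $2$. For almost all reductions, Proposition \ref{p-periodic} gives the zip map of \ref{ss-zipmap}.
Let $\alpha_1,\dots,\alpha_c$ be the path of Lemma \ref{l-path}, and put
$$
Z=Z_{\alpha_1}\cap\dots\cap Z_{\alpha_c}.
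$$
By Proposition \ref{p-codim} and Lemma \ref{l-nonempty}, the closed subset $\oX_k(Z)$ of the projective variety $\oX_k$ is nonempty,
and its components have dimension at least $n-c$. The path meets $I(F)$ for every proper rational boundary component $F$.
So by Proposition \ref{p-boundary}, the set $\oX_k(Z)$ is disjoint from $B$. Its components are therefore complete subvarieties of $X_k$.
By the first paragraph they have dimension exactly $n-c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-exc}]
The domains $D_v$ have dimension $16$ for $E_6$ and $27$ for $E_7$. Let $\alpha$ be the vertex $2$ for $E_6$, and the vertex $1$ for $E_7$.
By Theorem \ref{t-general} and the table in \ref{ss-boundary}, it is enough to show that the maximal parabolic subgroup of $G'$ obtained by deleting $\alpha$
has a conjugate defined over $K$. Indeed, then $r_v(F_1)=1$ for all $v$, so $c=4$ for $E_6$ and $c=6$ for $E_7$.

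The vertex $\alpha$ is fixed by the symmetries of the diagram. So the parabolic subgroups of this type form a projective homogeneous variety over $K$.
By Harder \cite[Satz 4.3.3]{Harder}, such a variety has a $K$-point if it has a point over every completion of $K$.
At the real places it has a point by the table. At a finite place we use the classification in \cite{Tits}. The group is either quasi-split,
or of index ${}^1E_{6,2}^{16}$ with distinguished vertices $2,4$, or of index $E_{7,4}^9$ with distinguished vertices $1,3,4,6$.
In each case $\alpha$ is distinguished.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-powers}]
The vanishing is Proposition \ref{p-vanishing}. By Theorem \ref{t-general}, some reduction $X_k$ contains a complete subvariety of dimension $n-c$.
The class $c_1(K_{X_k})^{n-c}$ has positive degree on it, so it is nonzero in $l$-adic cohomology. By \ref{ss-spread}, the same holds over $\C$.
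\end{proof}

\end{document}
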